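# The sixth and eighth cohomology groups of the moduli spaces of stable curves are tautological

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over $\mathbb C$, with rational cohomology. Arbarello and Cornalba [AC] proved that, for all $g$ and $n$, the group $H^k(\overline M_{g,n})$ vanishes for $k=1,3,5$ and is spanned by tautological classes for $k=2$. The best later results are the following.

**Odd degrees.** Bergström, Faber and Payne [BFP] proved vanishing for $k=7,9$. This is optimal, since $H^{11}(\overline M_{1,11})\ne0$. Degrees 11, 13 and 15 are studied in [CLP1], [CLPW] and [BIKL].

**Even degrees.** Polito [Po] proved that $H^4$ is tautological for $g\ge8$. Canning, Larson and Payne [CLP2] proved this for all $g$. Their work also shows that $H^6$ is tautological for $g\notin\{7,8,9\}$; see the survey [Pa]. They proved that the *homology* $H_k$ is tautological for even $k\le14$, which shows that $H^k$ is of Tate type but does not produce algebraic classes in it. They conjecture that $H^k$ is tautological for all even $k\le20$. For all $g$ and $n$ simultaneously, this was known only for $k\le4$.

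We prove the next two cases.

**Theorem A.** *The groups $H^6(\overline M_{g,n})$ and $H^8(\overline M_{g,n})$ are tautological for all $g,n$ with $2g-2+n>0$. The group $H^{10}(\overline M_{g,n})$ is tautological for $g\ge13$ and all $n$.*

With [AC, BFP, CLP2], this shows that all cohomology of $\overline M_{g,n}$ of degree at most 9 is tautological. In particular, the Hodge and Tate conjectures hold in codimensions 3 and 4 on every $\overline M_{g,n}$ (see [Pa, §3]). We do not determine the relations among the generators, and we do not settle degree 10 in all genera.

We also prove a statement in every even degree. The range used in [CLP2] is $g\ge 3k/2+1$.

**Theorem B.** *If $k$ is even and $g\ge 3k/2-2$, then $W_kH^k(M_{g,n})$ is tautological for all $n$.*

Let $\Gamma_g$ be the mapping class group of a genus $g$ surface with one boundary component, and let $V=V_g$ be the first rational homology of that surface. Homological stability with coefficients $V^{\otimes s}$ is due to Ivanov [Iv], with improvements in [Bo, GKRW]. We need the exact range, which we prove along the way.

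**Theorem C.** *The map $H_p(\Gamma_g;V^{\otimes s})\to H_p(\Gamma_{g+1};V^{\otimes s})$ is injective for $2g\ge3p+s$ and surjective for $2g\ge3p+s-1$. If $2g=3p+s-2$, its cokernel is one-dimensional.*

**Method.** As in [CLP2], we reduce to the pure cohomology of $M_{g,n}$. We assemble the twisted homology of all the $\Gamma_g$ into one commutative algebra. Non-tautological pure classes then correspond to torsion for the stabilization element $\sigma$. The connectivity theorem of Galatius, Kupers and Randal-Williams [GKRW], whose approach to secondary stability we adapt, restricts the generators and relations of this algebra. Modulo $\sigma$, the part at the edge of the stable range is a Veronese ring, and its syzygies exclude pure torsion just beyond the edge. The remaining new cases, $M_8$, $M_9$, $M_{8,1}$ and $M_{8,2}$, are treated geometrically.

## 2. Pure cohomology and stable classes

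For a smooth variety or quotient stack $X$, put $PH^k(X)=W_kH^k(X)$. We use two standard consequences of mixed Hodge theory [De].

**(P1)** Let $Y\subset X$ be closed, and let $\widetilde Y\to Y$ be proper and surjective with $\widetilde Y$ smooth. Then $PH^*(\widetilde Y)\to PH^*(X)\to PH^*(X\setminus Y)\to0$ is exact.

**(P2)** The pure cohomology of a vector, projective or Grassmann bundle is generated by that of the base and the Chern classes of the universal bundles. The pure cohomology of a $\mathbb G_m$-bundle is that of the base modulo the Euler class.

For even $k$, let $\mathsf T(k,g,n)$ be the statement that $PH^k(M_{g,n})$ is tautological.

**Lemma 2.1.** *Let $k\le10$ be even. Suppose $H^j(\overline M_{g',n'})$ is tautological for all even $j<k$ and all $g',n'$. Then $\mathsf T(k,g,n)$ implies that $H^k(\overline M_{g,n})$ is tautological.*

*Proof.* Apply (P1) to the gluing maps. A Künneth summand of $H^{k-2}$ with two odd factors has a factor of degree 1 or 3, so it vanishes by [AC]. ∎

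For $g\ge1$, let $\mathcal C_g^n$ parametrize smooth curves with $n$ points, not necessarily distinct. Its tautological ring is generated by the $\kappa$ classes, the cotangent classes $\psi_i$ and the diagonals. These rings are preserved by pullback and pushforward along projections and diagonals. Suppose that $\mathsf T(j,g,m)$ holds for all even $j<k$ and all $m$. Then (P1) shows that $\mathsf T(k,g,n)$ is equivalent to $PH^k(\mathcal C_g^n)$ being tautological.

Let $\vec M_g$ parametrize triples $(C,x,v)$, with $v$ a nonzero tangent vector at $x$. It is a $K(\Gamma_g,1)$. Let $\vec{\mathcal C}_g^{\,s}$ be the $s$-fold fibre power of its universal curve, with points $x_1,\dots,x_s$. This is a $\mathbb G_m$-bundle over $\mathcal C_g^{s+1}$ with Euler class $-\psi_x$. Put $o_i=[x_i=x]$, so that $o_i^2=o_i\psi_i=0$. The relative Künneth decomposition is

$$H^*(\vec{\mathcal C}_g^{\,s})=\bigoplus_{I\cap J=\emptyset}\Big(\prod_{j\in J}o_j\Big)\cdot H^*(\Gamma_g;V^{\otimes I}).\tag{2.1}$$

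Here $I,J\subset\{1,\dots,s\}$, and $H^p(\Gamma_g;V^{\otimes I})$ is pulled back from the factors in $I$ and has degree $p+|I|$.

On one more copy of the curve, with point $y$, put $\ell_i=[y=x_i]-[y=x]-o_i$. Applying the correspondence $\ell_i$ in each factor gives the projector $\varpi$ onto $H^*(\Gamma_g;V^{\otimes s})$. For a monomial $m=\psi_y^a\prod_{i\in I}\ell_i$ with $a+|I|\ge2$, let $\langle m\rangle$ be its integral over $y$. For example,
$$\langle\psi^2\rangle=\kappa_1,\qquad \langle\psi\ell_1\rangle=\psi_1-(2g-2)o_1.$$

These twisted Miller–Morita–Mumford classes are additive under boundary connected sum. By Madsen–Weiss [MW] and Kawazumi [Ka] (see also [Lo2]), their products in which each index $1,\dots,s$ occurs exactly once form a basis of the stable cohomology with coefficients $V^{\otimes s}$. We call their linear combinations *stable classes*. The projector $\varpi$ sends a tautological monomial to zero or to a multiple of such a product.

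Let $\mathsf S(k,g,s)$ be the statement that the weight $k$ part of $H^{k-s}(\Gamma_g;V^{\otimes s})$ consists of stable classes.

**Lemma 2.2.** *Let $k$ be even, and assume $\mathsf T(j,g,m)$ for all even $j<k$ and all $m$.*

*(a) $\mathsf T(k,g,s+1)$ implies $\mathsf S(k,g,s)$.*

*(b) For $g\ge2$, the statements $\mathsf S(k,g,n)$ and (if $n>0$) $\mathsf T(k,g,n-1)$ together imply $\mathsf T(k,g,n)$.*

*Proof.* For (a), use (P2) and apply $\varpi$.

For (b), pull $\alpha\in PH^k(\mathcal C_g^n)$ back to $\vec{\mathcal C}_g^{\,n}$ and decompose it by (2.1). The components with $J\neq\emptyset$ are tautological by the hypothesis on lower degrees. The component with $I=\{1,\dots,n\}$ is tautological by $\mathsf S(k,g,n)$. Every other component is pulled back along a map forgetting some $x_i$.

By (P2), on $\mathcal C_g^{n+1}$ we therefore have $\alpha=t+\sum\beta_i$, where $t$ is tautological and $\beta_i$ is the pullback of a pure class along the map forgetting $x_i$. Multiply by $\psi_x$ and integrate over $x$. This writes $(2g-2)\alpha$ as a tautological class plus pullbacks from $PH^k(\mathcal C_g^{n-1})$. ∎

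## 3. Low genus

We use the following known results.

**(K1)** $H^k(\overline M_{g,n})$ is tautological for $k\le4$, and for even $k\le20$ when $g\le2$. See [AC, CLP2]; the second statement rests on work of Keel and Petersen.

**(K2)** $PH^*(M_{g,n})$ is tautological for $g=3,4,5,6,7$ and $n\le11,11,7,5,3$ respectively. Indeed, these spaces have tautological Chow rings and the Chow–Künneth generation property [CL2, CLP2], and that property makes pure cohomology algebraic [CLP2].

**Lemma 3.1.** *$PH^*(M_8)$ and $PH^*(M_9)$ are tautological.*

*Proof.* The Chow rings are tautological [CL1]. So it suffices to show that the lowest weight Borel–Moore homology is spanned by algebraic cycles. This property passes to open substacks, to proper surjective images, and from the strata of a stratification to their union. It is unaffected by finite gerbes. It holds for $[Y/G]$ when $G$ is a linear algebraic group and $Y$ is a representation or a Grassmannian of a representation.

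Stratify by gonality. For $d\le5$, the locus of gonality $d$ is a proper image of an open substack of a Hurwitz stack. Stratify the latter by the splitting types of the Casnati–Ekedahl bundles. Up to a finite gerbe, each stratum is open in a quotient $[Y/G]$ with $Y$ a representation. This is classical for $d\le3$ and is proved in [CL1] for $d=4,5$. The only remaining locus consists of the genus 9 curves of gonality 6. Up to a finite gerbe, it is open in the quotient of a Grassmannian by $\mathrm{Sp}_6$ [CL1]. ∎

The next lemma is a version of an argument in [Fa]. Let $n\ge1$, let $U\subset M_g$ be open, and let $U_n\subset M_{g,n}$ be its preimage. Let $\mathcal G\to U_n$ be the reduced space of $g^r_d$'s, which is proper over $U_n$. Denote its universal curve by $\pi$ and its universal series by $\mathcal U\subset\pi_*\mathcal L$, with $\mathcal L$ trivialized along $x_1$. Call a class on $\mathcal G$ *natural* if it is a polynomial in
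$$\psi_i,\qquad c_1(x_i^*\mathcal L),\qquad \pi_*(\psi^ac_1(\mathcal L)^b),\qquad c_j(\mathcal U).$$

**Lemma 3.2.** *If $\mathcal G$ is smooth and irreducible of the expected dimension, then natural classes push forward to tautological classes on $U_n$.*

*Proof.* For $N\gg0$, consider the Grassmann bundle of $(r+1)$-planes in $\pi_*\mathcal L(Nx_1)$ over the relative $\mathrm{Pic}^d$. In it, $\mathcal G$ is the zero set of a section of $\mathcal U^\vee\otimes\pi_*(\mathcal L(Nx_1)|_{Nx_1})$. Hence $[\mathcal G]$ is a rational multiple of the top Chern class.

By Grothendieck–Riemann–Roch (GRR), a natural class pushes forward to $\mathrm{Pic}^d$ as a polynomial in the first three kinds of classes. Pull this back along the proper, generically finite map
$$(y_1,\dots,y_g)\mapsto\mathcal O\big(\textstyle\sum y_j+(d-g)x_1\big).$$
The result is tautological on an open subset of $\mathcal C_g^{n+g}$, so its pushforward to $U_n$ is tautological. ∎

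**Proposition 3.3.** *$\mathsf T(8,8,n)$ holds for $n=1,2$.*

*Proof.* Start with $U=M_8$, of dimension 21. We shrink $U$, checking with (P1) that the classes lost from $PH^8(U_n)$ are tautological.

We may always remove a closed subset of dimension at most 17, since the classes lost are pulled back from $M_8$ and Lemma 3.1 applies. First remove the curves with a $g^2_6$. They are hyperelliptic, trigonal, bielliptic or birational to plane sextics, so they form such a subset.

*Step 1: tetragonal curves.* A $g^1_4$ on a curve in $U$ defines a degree 4 cover $f:C\to\mathbb P^1$. Put $L=f^*\mathcal O(1)$. We recall the structure theorem of [CE], in the form used in [CL1]. The bundles
$$E=(f_*\mathcal O/\mathcal O)^\vee,\qquad F=\ker(\mathrm{Sym}^2E\to f_*\omega_f^2)$$
have degree 11 and splitting types $e_1\le e_2\le e_3$ and $f_1\le f_2$. Let $\zeta$ and $z$ be the hyperplane and fibre classes on the scroll associated with $E$. Then $C$ is the intersection of two divisors of classes $2\zeta-f_iz$.

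Up to a finite gerbe, the covers with given splitting types form an open substack of $[H^0(F^\vee\otimes\mathrm{Sym}^2E)/G]$. Here $G\subset\mathrm{SL}_2\ltimes(\mathrm{Aut}\,E\times\mathrm{Aut}\,F)$ is the subgroup preserving an isomorphism $\det E\cong\det F$. This stratum has dimension
$$19-h^1(\mathrm{End}\,E)-h^1(\mathrm{End}\,F)+h^1(F^\vee\otimes\mathrm{Sym}^2E).$$

We have $e_1\ge3$, since otherwise $h^0(2L)\ge4$ and $K-2L$ gives a $g^2_6$. We have $f_2\le2e_2$, since otherwise the second equation is divisible by a linear form. The possible types are therefore
$$(3,4,4;5,6),\quad(3,4,4;4,7),\quad(3,4,4;3,8),\quad(3,3,5;5,6),$$
with dimensions $19,17,16,17$. Remove the closures of the images of the last three. The space $\mathcal G$ of $g^1_4$'s over $U_n$ is then smooth and irreducible of the expected dimension.

For the first type, $2\zeta-5z$ is very ample. The class $2\zeta-6z$ is base point free and separates any two points not both on the minimal section. The two classes have degrees 1 and 0 on that section, so $C$ contains at most one of its points. Thus the marked points impose independent conditions on the equations. It follows that $\mathcal G$ is open in a vector bundle over an open substack of $[(\text{scroll})^n/G]$.

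By (P1) and (P2), $PH^*(\mathcal G)$ is generated by $z(x_i)$, $\zeta(x_i)$, and the Chern classes of $\mathcal U$ and of the Harder–Narasimhan factors of $E$ and $F$. The classes $z(x_i)$ and $\zeta(x_i)=c_1(x_i^*\omega_f)$ are natural. By GRR, $\mathrm{ch}(E)$ and $\mathrm{ch}(F)$ have the form $a+bz$ with $a,b$ natural. The bundles $E(-4),E(-3),F(-6),F(-5)$ have no higher direct images on $\mathcal G$, so their direct images have natural Chern classes. These determine the Chern classes of the Harder–Narasimhan factors. By Lemma 3.2, we may remove the tetragonal locus.

*Step 2: half-canonical nets.* Now every $g^2_7$ on a curve in $U$ is complete and base point free, so it maps the curve birationally to a plane septic. The septic has only double points, since a point of higher multiplicity gives a $g^1_4$. Its adjoint scheme $\Xi$ is therefore curvilinear of length 7, and its equation lies in $I_\Xi^2$. By Bézout's theorem, no line contains a length 4 subscheme of $\Xi$.

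Blow up the seven possibly infinitely near points of $\Xi$. On the resulting surface, $C$ has class $7h-2\sum\eta_j$, where $h$ is the line class and the $\eta_j$ are the exceptional classes. Its normal bundle has degree 21. Hence $|C|$ has dimension 14, and any two distinct points of $C$ impose independent conditions on it.

Let $\Theta\subset U$ be the closed locus of curves with a $g^2_7$, say $L$, such that $2L=K$. Adjoint conics cut out the complete series $|K-2L|$, so in this case $\Xi$ lies on a conic. The conic is smooth by the statement about lines. The curves with $\Xi$ nonreduced depend on at most $6+14-3=17$ moduli, and we remove the closure of their locus.

Let $\Theta'$ parametrize a point of $M_{0,7}$, viewed as seven points on a conic, together with a smooth member of $|7h-2\sum\eta_j|$ lying in $U$. It is smooth of dimension 18 and quasi-finite over $\Theta$. After removing another subset of dimension at most 17, the map $\Theta'\to\Theta$ is finite and surjective.

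The $n$-pointed version $\Theta'_n$ is open in a projective bundle over an open subset of the $n$-th fibre power of the family of blown-up planes. So $PH^2(\Theta'_n)$ is spanned by pullbacks from $PH^2(\Theta')$ and the classes $h(x_i)$ and $\eta_j(x_i)$. By $S_7$-symmetry, the pushforward of $\eta_j(x_i)$ to $U_n$ does not depend on $j$. On each curve, $\sum\eta_j\sim2h\sim K$. Thus $\sum_j\eta_j(x_i)$ and $2h(x_i)$ equal $\psi_i$ modulo pullbacks from $\Theta'$.

The image of $PH^2(\Theta'_n)$ is therefore spanned by the classes $\psi_i[\Theta]$ and by pullbacks from $PH^8(U)$. These are tautological by Lemma 3.1. Remove $\Theta$.

*Step 3: the other plane septics.* Let $L$ be a $g^2_7$ on a non-tetragonal genus 8 curve, with $2L\ne K$. By Ide and Mukai [IM], the series $|L|$ and $|K-L|$ embed $C$ in $\mathbb P^2\times\mathbb P^2$ as a complete intersection of bidegrees $(1,1),(2,1),(1,2)$.

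Put $\mathcal U'=\pi_*(\omega\otimes\mathcal L^{-1})=(R^1\pi_*\mathcal L)^\vee$. By the Koszul resolution, the kernels of
$$\mathcal U\otimes\mathcal U'\to\pi_*\omega,\qquad \mathrm{Sym}^2\mathcal U\otimes\mathcal U'\to\pi_*(\omega\otimes\mathcal L),\qquad \mathcal U\otimes\mathrm{Sym}^2\mathcal U'\to\pi_*(\omega^2\otimes\mathcal L^{-1})$$
have constant ranks $1,4,4$. Counting ranks shows that the three maps are surjective. The first equation, and the other two modulo multiples of the first, thus define three line bundles.

This identifies the reduced space of unpointed $g^2_7$'s over $U$ with an open substack of $[Y/\mathrm{PGL}_3^2]$, where $Y$ is a $\mathbb P^{14}\times\mathbb P^{14}$-bundle over $\mathbb P^8$. The inverse map takes the complete intersection. This space is smooth and irreducible of the expected dimension 20.

All three bidegrees are very ample. So the pointed space $\mathcal G$ is open in a tower of projective bundles over the configuration space of $n$ points of $\mathbb P^2\times\mathbb P^2$, modulo $\mathrm{PGL}_3^2$. Its pure cohomology is generated by the Chern classes of $\mathcal U$, $\mathcal U'$, $x_i^*\mathcal L$, $x_i^*\omega$ and the three line bundles. These are natural, by GRR and the surjections above. By Lemma 3.2, we may remove all curves with a $g^2_7$.

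*Step 4: the remaining curves.* By Mukai [Mu1, Mu2], a genus 8 curve with no $g^2_7$ is a transverse section $G(2,6)\cap\mathbb P^7$. Isomorphisms between such sections are induced by $\mathrm{PGL}_6$. They are induced uniquely, because the rank 2 bundle giving the embedding is stable. So an open substack of $[G(8,\Lambda^2\mathbb C^6)/\mathrm{PGL}_6]$ maps to $U$ by an equivalence on complex points. Both stacks are smooth, so this map is an isomorphism.

Hence $U_n$ is open in a Grassmann bundle over the configuration space of $n$ points of $G(2,6)$, modulo $\mathrm{PGL}_6$. We may replace this group by $\mathrm{SL}_6$. Then $PH^*(U_n)$ is generated by pullbacks from $PH^*(U)$ and by the Chern classes of the rank 2 bundles at the marked points. The former are tautological by Lemma 3.1. The latter have degree at most 4, so they are tautological by (K1). ∎

## 4. The homology algebra

Fix a finite-dimensional complex vector space $W$ and put
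$$\mathcal H=\bigoplus_{g,p,s\ge0}H_p\big(\Gamma_g;\Lambda^s(V_g\otimes W)\big).$$
By Schur–Weyl duality, statements about $\mathcal H$ for all $W$ are equivalent to $S_s$-equivariant statements with coefficients $V^{\otimes s}$. Classes invariant under permuting the points of $\vec{\mathcal C}_g^{\,s}$ correspond to $\mathrm{Sym}^sW$.

Boundary connected sum makes $\mathcal H$ an algebra, with genus zero part $\mathbb C$. Stabilization is multiplication by the generator $\sigma\in H_0(\Gamma_1)$. We use the additive gradings
$$k=p+s,\qquad \delta=3p+s-2g=3k-2(g+s).$$
For a graded object $X$, write $X[k,\delta]$ for the corresponding part. Note that $k-\delta=2(g-p)$, and that $\sigma\in\mathcal H[0,-2]$.

**Lemma 4.1.** *The algebra $\mathcal H$ is graded commutative with respect to $k$. There is a spectral sequence of algebras with $E^2_r=\mathrm{Tor}_r^{\mathcal H}(\mathbb C,\mathbb C)$ and differentials*
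$$d^m:E^m_{r+m}[k-m+1,\delta-3m+3]\to E^m_r[k,\delta]$$
*preserving $g$ and $s$. Moreover, $E_r^\infty[k,\delta]=0$ for $k>\delta+2r$.*

*Proof.* The groupoid $\mathsf G=\coprod\Gamma_g$ is strict monoidal and braided [GKRW, §3]. The braiding interchanges the summands of $V_g\oplus V_h$. So $g\mapsto\Lambda^*(V_g\otimes W)$ is a braided strong monoidal functor to graded vector spaces. The normalized chains of $\mathsf G$ with these coefficients form an augmented dg algebra $R$ with homology $\mathcal H$. Filter its bar construction by word length $r$. This gives the spectral sequence.

The splitting complex $\mathcal S(g)$ of [GKRW] has as its $(r-2)$-simplices the cosets
$$\Gamma_g/(\Gamma_{g_1}\times\dots\times\Gamma_{g_r}),\qquad g_i>0,\quad\textstyle\sum g_i=g.$$
By the Künneth formula and Shapiro's lemma, the genus $g>0$ part of the bar construction computes the homology of $\Gamma_g$ with coefficients in $\widetilde C_{*-2}(\mathcal S(g))\otimes\Lambda^*(V_g\otimes W)$. The complex $\mathcal S(g)$ is $(g-3)$-connected [GKRW, Theorem 3.4]. Hence $E^\infty_r$ vanishes for $r+p<g$, that is, for $k>\delta+2r$.

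The braiding makes $\oplus:\mathsf G\times\mathsf G\to\mathsf G$ strong monoidal, compatibly with the coefficients. Replace its source by the equivalent monoidal groupoid whose objects are words in the objects of $\mathsf G\times\mathsf G$. The functor then becomes strict. We obtain a zigzag of augmented dg algebra maps from $R\otimes R$ to $R$, whose backward arrow is a quasi-isomorphism and which induces multiplication on $\mathcal H$. This proves commutativity. Combined with the shuffle map of bar constructions, it gives a pairing of spectral sequences inducing the usual product on Tor. ∎

**Lemma 4.2.** *The algebra $\mathcal H$ has a further nonnegative grading whose degree zero part $P$, the pure part, is dual to pure cohomology. The statement $\mathsf S(k,g,s)$ holds if and only if, for all $W$, every power of $\sigma$ is injective on the corresponding part of $P$.*

*Proof.* The genus $g$ part of $\mathcal H$ is $H_*(X_g;\mathbb C)$, where $X_g$ is the $(\dim W)$-th fibre power of the universal Jacobian over $\vec M_g$. The Abel–Jacobi map identifies the resulting mixed Hodge structures with those in (2.1).

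We check that the product respects them. Extend $X_{g+h}$ over the pointed curves of compact type. Consider the stratum where curves of genera $g$ and $h$ are attached to a rational component carrying the marked point. Let $N^\circ$ be its normal bundle minus the two axes. Fixing tangent vectors at the three special points of $\mathbb P^1$ gives an algebraic map $X_g\times X_h\to N^\circ$.

The product is dual to the specialization map $H^*(X_{g+h})\to H^*(N^\circ)$ followed by pullback. On the deformation to the normal bundle, with parameter $t$, specialization is
$$\alpha\mapsto\pm\mathrm{Res}_{t=0}(\alpha\cup dt/t).$$
It is therefore a morphism of mixed Hodge structures.

Deligne's splitting of the weight filtration is functorial and compatible with tensor products. Give a class of degree $k$ and weight $-w$ the new degree $w-k\ge0$. The last assertion follows by duality. ∎

We next set up some commutative algebra; see [Av] for minimal models. All constructions respect all the gradings. Choose a minimal model
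$$(\mathbb C[\sigma]\otimes\mathrm{Sym}\,Z,\,d)\xrightarrow{\ \simeq\ }\mathcal H,\qquad Z=\bigoplus_{i\ge0}Z_i,$$
where Sym denotes the free graded commutative algebra and $i$ is the resolution degree. Thus $Z_0$ consists of the minimal generators other than $\sigma$, and $Z_1$ of the minimal relations. We have
$$\mathrm{Tor}^{\mathcal H}(\mathbb C,\mathbb C)=\Lambda[u]\otimes\mathcal T.$$
Here $u\in\mathrm{Tor}_1[0,-2]$ is the suspension of $\sigma$, and $\mathcal T$ is free on the suspension of $Z$. In particular, $Z_i\subset\mathcal T_{i+1}$.

The model modulo $\sigma$ has Tor algebra $\mathcal T$. Its homology is the Koszul homology of $\sigma$:
$$A=A^0\oplus A^1,\qquad A^0=\mathcal H/\sigma\mathcal H,\qquad A^1=\bar\sigma\cdot\mathrm{Ann}(\sigma),\qquad A^1A^1=0.$$
The symbol $\bar\sigma$ has the same $(k,\delta)$ as $\sigma$. The bar spectral sequence of this dg algebra gives:

**(H1)** $\mathcal T_r$ is a subquotient of $\bigoplus_{i+j=r}\mathrm{Tor}_j^A(\mathbb C,\mathbb C)^{(i)}$. The summand is computed from bar words of length $j$ with exactly $i$ letters in $A^1$.

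Write $S=\mathrm{Sym}\,Z_0$ and $\mathcal H=S[\sigma]/I$. Reduction modulo $\sigma$ gives an exact sequence $0\to A^1\to I/\sigma I\to S\to A^0\to0$. Tensoring over $S$ with $\mathbb C$ gives:

**(H2)** There is an exact sequence
$$\mathrm{Tor}_2^S(A^0,\mathbb C)\to A^1/A^0_+A^1\to Z_1\to\mathrm{Tor}_1^S(A^0,\mathbb C)\to0,$$
where $A^0_+$ is the part of positive genus.

**Lemma 4.3.** *Fix $s$, let $i\in\{0,1\}$, and let $k>\delta+2i+2$. Suppose that, for this $s$,*
$$\mathcal T_{i+3}[k-1,\delta-3]=0,\qquad \mathrm{Tor}^{\mathcal H}_{i+1+m}[k-m+1,\delta-3m+3]=0\quad(m\ge3).$$
*Then $Z_i[k,\delta]=0$ for this $s$.*

*Proof.* The group $E^2_{i+1}[k,\delta]$ supports no differential and does not survive. By the second hypothesis, it is the image of $d^2$. By the first, the source of $d^2$ consists of multiples of $u$. Since $d^2(uz)=\pm u\,d^2z$, the target also consists of multiples of $u$. Thus $\mathcal T_{i+1}[k,\delta]=0$. ∎

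## 5. The stable range and degree six

Let $\epsilon\in H^1(M_{g,1};V)$ be the class of the degree zero divisor $K-(2g-2)x$. It pulls back to $\langle\psi\ell_1\rangle$. For $g\ge2$ it is a basis of both $H^1(M_{g,1};V)$ and $H^1(\Gamma_g;V)$ [Mo].

For $g=3$, the contraction of $\epsilon$ with itself is, up to sign,
$$\theta=\int_y(\psi_y-4[y=x])^2=\kappa_1-24\psi.$$
Here and below, $\kappa$ classes are pulled back from $M_g$. Pushing forward to $M_3$ gives
$$\pi_*(\psi\theta)=-20\kappa_1\ne0,\qquad \pi_*(\theta^2)=384\kappa_1\ne0.\tag{5.1}$$

**Lemma 5.1.**

*(a) The $k=0$ part of $\mathcal H$ is $\mathbb C[\sigma]$. Also $\mathcal H[1,-1]=0$, and $\mathcal H[1,1]=H_1(\Gamma_1)$ is spanned by one class $\tau$.*

*(b) $\mathcal H[2,2]=0$, and $\mathcal H[2,0]=\mathbb C\lambda\oplus W\oplus\mathrm{Sym}^2W$ maps isomorphically to stable homology. Here $\lambda$ spans $H_2(\Gamma_3)$.*

*(c) $\mathcal H[3,1]$ vanishes for $s\le1$.*

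*Proof.* Parts (a) and (b) restate classical facts. Rationally, $H_1(\Gamma_1)$ has rank one, $H_1(\Gamma_2)=H_2(\Gamma_2)=0$, and $H^2(\Gamma_3)$ has basis $\kappa_1$. We have $H_*(\Gamma_1;V)=0$, because a central element acts by $-1$. Finally, $H^1(\Gamma_2;V)$ has basis $\langle\psi\ell_1\rangle$, and $H^0(\Gamma_1;V^{\otimes2})$ has basis $\langle\ell_1\ell_2\rangle$.

For (c) we must show that $H^3(\Gamma_4)=0$ and $H^2(\Gamma_3;V)=0$. We use the Gysin sequence of $\vec M_g\to M_{g,1}$.

By [WZ], $H^3(M_{4,1})=0$ and $H^2(M_{4,1})$ has basis $\psi,\kappa_1$. Suppose $\psi(a\psi+b\kappa_1)=0$. Pushing forward this relation and its product with $\psi$ gives $a+6b=0$ and $a\kappa_2+b\kappa_1^2=0$. On $M_4$ we have $3\kappa_1^2=32\kappa_2\ne0$ [Fa]. So $a=b=0$, and $H^3(\Gamma_4)=0$.

Next,
$$H^2(M_{3,1};V)=H^2(M_3;V)\oplus H^1(M_3;V^{\otimes2})\oplus H^0(M_3;V).$$
The first summand lies in $H^3(M_{3,1})=0$ [Lo1]. The second vanishes by Johnson's theorem: for $g\ge3$, the only irreducible symplectic local system on $M_g$ with nonzero $H^1$ is the primitive part of $\Lambda^3V$ [Ha]. The third is zero. Finally $\psi\epsilon\ne0$ by (5.1). So $H^2(\Gamma_3;V)=0$. ∎

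**Proposition 5.2.**

*(a) $A^0$ is concentrated in $\delta\ge0$, and $A^1$ in $\delta\ge-1$.*

*(b) $Z_0[k,\delta]=0$ if $\delta\le1$ and $k>\delta+2$. Also $Z_1[k,\delta]=0$ if $\delta\le0$ and $k>\delta+4$.*

*Proof.* We induct on the genus $g$. A word contributing to $\mathcal T_r$ in (H1) has at most $\lfloor r/2\rfloor$ letters in $A^1$. If $r\ge3$, it has at least two letters, so each letter has smaller genus than the word. By induction, in genus at most $g$,
$$\delta\ge-\lfloor r/2\rfloor\ \text{ on }\mathcal T_r\quad(r\ge3),\qquad \delta\ge-2-\lfloor (r-1)/2\rfloor\ \text{ on }\mathrm{Tor}_r^{\mathcal H}\quad(r\ge4).\tag{5.2}$$
If $i\in\{0,1\}$ and $\delta\le1-i$, then
$$\delta-3<-\lfloor(i+3)/2\rfloor,\qquad \delta-3m+3<-2-\lfloor(i+m)/2\rfloor\quad(m\ge3).$$
So Lemma 4.3 gives (b) in genus $g$.

By (b), a generator of $A^0$ with $\delta<0$ has $(k,\delta)=(0,-2)$ or $(1,-1)$. Lemma 5.1(a) excludes both. Hence $S$, $A^0$ and $\mathrm{Tor}^S(A^0,\mathbb C)$ have $\delta\ge0$ in genus at most $g$.

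By (H2) and induction, the part of $A^1$ of genus $g$ with $\delta\le-2$ embeds in $Z_1$. By (b), it vanishes unless $k\le\delta+4$. In that case its elements are $\bar\sigma x$, where $\sigma x=0$ and $x$ has $k=0$ or lies in $\mathcal H[1,-1]$ or $\mathcal H[2,0]$. Lemma 5.1 gives $x=0$. ∎

The bounds (5.2) now hold in every genus. Part (a) is exactly the injectivity and surjectivity in Theorem C. In particular,
$$\mathsf S(k,g,s)\ \text{ holds if }\ g+s\ge3k/2.\tag{5.3}$$

**Corollary 5.3.** *$H^6(\overline M_{g,n})$ is tautological for all $g,n$.*

*Proof.* By (K1), (K2) and Lemma 3.1, $\mathsf T(6,g,n)$ holds if $g\le2$ or $g+n\le8$. The other cases follow by induction on $n$ from (5.3) and Lemma 2.2(b). Now apply Lemma 2.1. ∎

## 6. The edge of the stable range

Put $B_j=A^0[2j,0]$ and $B=\bigoplus_jB_j$.

**Proposition 6.1.** *The algebra $B$ is isomorphic to the Veronese ring $\bigoplus_j\mathrm{Sym}^{2j}(\mathbb C\oplus W)$, with $s$ the degree in $W$.*

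*Proof.* By Proposition 5.2(b) and (H2), $B$ is generated by $B_1=\mathcal H[2,0]$ and has only quadratic relations. The Veronese ring is also quadratic. So it suffices to identify $B_2^\vee\subset\mathrm{Sym}^2B_1^\vee$.

The group $\mathcal H[4,0]$ is already stable. So $B_2^\vee$ is the space of relations among stable classes with $k=4$ that hold in genus $5-s$. By additivity, a single class $\langle m\rangle$ vanishes on $B_1\cdot B_1$. The inclusion into $\mathrm{Sym}^2B_1^\vee$ therefore takes a relation to its quadratic part. In particular, a relation is determined by its quadratic part. We find all relations with coefficients $V^{\otimes s}$.

*Case $s=0$, $g=5$.* We have $5\kappa_1^2=72\kappa_2$ [Fa].

*Case $s=1$, $g=4$.* The 3-spin relation [PPZ] on $M_{4,1}$ reads $144\psi^2-24\kappa_1\psi=5\kappa_1^2-72\kappa_2$. Applying $\varpi$ gives
$$6\langle\psi^2\ell_1\rangle-\kappa_1\langle\psi\ell_1\rangle=0.\tag{6.1}$$
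In these two cases there is only one quadratic monomial, so there is no further relation.

*Case $s=2$, $g=3$.* The degree 4 tautological classes on $M_{3,2}$ are spanned by $\psi_1^2$ and $\psi_2^2$ [BSZ]. So on $\mathcal C_3^2$ we have
$$\psi_1\psi_2=a_1\psi_1^2+a_2\psi_2^2+\Delta_{12}(b\psi_1+c\kappa_1).$$
Restriction to a fibre $C\times C$ gives $b=4$. Applying $\varpi$ gives
$$\langle\psi\ell_1\rangle\langle\psi\ell_2\rangle=4\langle\psi\ell_1\ell_2\rangle+c\,\kappa_1\langle\ell_1\ell_2\rangle.$$
Set $x_1=x_2$ and integrate over that point. This gives $\kappa_1=-4\kappa_1-6c\kappa_1$, so $c=-5/6$.

The same integration shows that $\kappa_1\langle\ell_1\ell_2\rangle\ne0$. A second relation would therefore make $\langle\psi\ell_1\rangle\langle\psi\ell_2\rangle$ a multiple of this class. By the Gysin sequence, we would have $\epsilon\otimes\epsilon=\beta\Omega$ on $M_{3,1}$, where $\Omega$ is the symplectic form and $\beta\in H^2(M_{3,1})$. Contracting with $\Omega$ gives $\theta=\pm6\beta$. Contracting with $\epsilon\otimes\epsilon$ gives $\theta^2=\pm\beta\theta$. Hence $\theta^2=0$, contradicting (5.1).

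*Case $s=3$, $g=2$.* The three embeddings $V\to V^{\otimes3}$ that insert $\Omega$ are linearly independent. So the three classes $\langle\psi\ell_i\rangle\langle\ell_j\ell_m\rangle$ are independent. Their sum and $\langle\ell_1\ell_2\ell_3\rangle$ both lie in $H^1(\Gamma_2;\Lambda^3V)\cong H^1(\Gamma_2;V)$, which has rank one. There is thus exactly one relation, and it is symmetric.

*Case $s=4$, $g=1$.* By the invariant theory of $\mathrm{SL}_2$, the three products $\langle\ell_i\ell_j\rangle\langle\ell_m\ell_q\rangle$ satisfy exactly one relation: their sum is zero.

For $\ell\in W^\vee$, put $b_\ell=\langle\psi\ell\rangle$ and $c_\ell=\langle\ell^2\rangle$, viewed in $B_1^\vee$. We have shown that $B_2^\vee$ is spanned by the elements
$$\kappa_1^2,\qquad \kappa_1b_\ell,\qquad b_\ell^2+\tfrac56\kappa_1c_\ell,\qquad b_\ell c_\ell,\qquad c_\ell^2.$$
Up to nonzero scalars, these are the coefficients of the polynomial $(\tfrac53\kappa_1t^2+2b_\ell t+c_\ell)^2$ in $t$. After rescaling $\kappa_1$, they therefore span the standard copy of $\mathrm{Sym}^4$ in $\mathrm{Sym}^2\mathrm{Sym}^2(\mathbb C\oplus W)^\vee$. ∎

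Taking multilinear parts in $W$ completes the proof of Theorem C. We shall use three consequences.

**(V1)** $B$ is a domain, and it is pure.

**(V2)** The map $\mathrm{Sym}\,B_1\to B$ is an isomorphism for $s\le1$.

**(V3)** $\mathrm{Tor}_2^{\mathrm{Sym}B_1}(B,\mathbb C)$ is concentrated in $k=6$. This is property $N_2$ of the quadratic Veronese embedding [Gr]: the syzygies among its quadrics are generated by linear ones.

## 7. Beyond the edge

**Lemma 7.1.** *$Z_1[k,2]=0$ for $k\ge8$ and $s\le1$.*

*Proof.* Work throughout in degrees $s\le1$. Put $\rho=\bar\sigma\tau\in A^1[1,-1]$. We first establish two facts.

(i) *The part of $A^1$ with $\delta=-1$ is $\mathbb C\rho$.* By Lemma 5.1(c), $A^1[3,-1]=0$. For $j\ge5$, Proposition 5.2 and (H2) give $A^1[j,-1]=B_1A^1[j-2,-1]$. So these groups vanish too.

(ii) *$A^1[j,0]\subset A^0_+A^1$ for $j\ge6$.* This follows from (H2), Proposition 5.2(b) and (V2).

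We now check the hypotheses of Lemma 4.3 with $i=1$ and $\delta=2$. For $m\ge4$ they follow from (5.2). For $m=3$, the bounds (5.2) give
$$\mathrm{Tor}_5^{\mathcal H}[k-2,-4]=u\mathcal T_4[k-2,-2].$$
By (i), the only word contributing to $\mathcal T_4$ with $\delta=-2$ is $[\rho|\rho]$. It has degree $2<k-2$, so this group vanishes.

It remains to show that $\mathcal T_4[k-1,-1]=0$. Two kinds of words contribute in (H1).

*Words of length 3 with one letter in $A^1$.* That letter is $\rho$, and the others lie in $B_+$. Since $B_+\rho=0$, the relevant complex is $\mathrm{Bar}(B)\otimes\rho\otimes\mathrm{Bar}(B)$. Its homology in length 3 is
$$\bigoplus_{a+b=2}\mathrm{Tor}_a^B(\mathbb C,\mathbb C)\otimes\rho\otimes\mathrm{Tor}_b^B(\mathbb C,\mathbb C).$$
As $B$ is quadratic, this lies in degree $5<k-1$.

*Words of length 2 with both letters in $A^1$.* These are $[\rho|a]$ and $[a|\rho]$, with $a\in A^1[k-2,0]$. By (ii), we may assume $a=a'c$ with $a'\in A^1$ and $c\in A^0_+$. Since $\rho a'=0$, the two words are, up to sign, the boundaries of $[\rho|a'|c]$ and $[c|a'|\rho]$. ∎

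Let $\overline P=P/\sigma P$ and $Q$ be the pure parts of $A^0$ and $A^1$.

**Proposition 7.2.** *The group $Q[k,\delta]$ vanishes in each of the following cases:*

1. *$\delta\le0$;*
2. *$\delta=2$ and $s=0$;*
3. *$\delta=2$, $s=1$ and $k\le8$.*

*Proof.* By [AC], (P1) and (P2), $P$ vanishes for $k=1,3$. By Proposition 5.2 and (H2), the $\delta=1$ part of $\overline P$ and the $\delta=-1$ part of $Q$ are generated over $B$ in degrees $k\le3$. So both vanish.

By (K1), Corollary 5.3, Lemma 2.2(a) and Lemma 4.2, $Q$ vanishes for even $k\le6$.

We treat the three cases in order, by induction on even $k\ge8$. In each case the decomposable elements $\overline P_+Q$ vanish, by induction and the earlier cases. The group $Z_1[k,\delta]$ vanishes by Proposition 5.2(b) or Lemma 7.1. By (H2), it suffices to show that the pure part of $\mathrm{Tor}_2^S(A^0,\mathbb C)[k,\delta]$ is zero. For $\delta=0$ this is (V3), which proves case 1.

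Now let $\delta=2$ and $s\le1$. Let $N$ be the $\delta=2$ part of $\overline P$, and let $Y$ be the pure $\delta=2$ part of $Z_0$. The pure $\delta=2$ part of the Koszul complex computing $\mathrm{Tor}^S(A^0,\mathbb C)$ has the subcomplex $\Lambda^*B_1\otimes N$. The quotient is $Y\otimes\Lambda^{*-1}B_1\otimes B$, which by (V2) has homology only in homological degree 1. So it suffices to show that $\Lambda^2B_1\otimes N$ contains no nonzero cycle in the given degree.

The $s=0$ part of $B_1$ is $\mathbb C\lambda$, so $\Lambda^2B_1$ has no $s=0$ part. This proves case 2.

For $s=1$ and $k=8$, a chain has the form $\sum(\lambda\wedge w)\otimes x_w$. Here $w$ runs through a basis of $W\subset B_1$, and $x_w\in\overline P[4,2]$ has $s=0$. If the chain is a cycle, then $\lambda x_w=0$ for every $w$. It therefore suffices to prove:

*Claim. If $x\in H_4(\Gamma_5)$ is pure and $\lambda x\in\sigma\mathcal H$, then $x=0$.*

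Fix $0\ne w\in W$. Let $D$ be cap product with $\epsilon\otimes w$, mapping the $s=0$ part of $\mathcal H$ to the $s=1$ part. Since $\epsilon$ is additive, $D$ is a derivation. It kills $\sigma$, preserves $k$ and lowers $\delta$ by 2. In particular, $D\lambda$ maps to zero in $A^0$ by Proposition 5.2(a). Hence $\lambda\,Dx=0$ in $B$, and (V1) gives $Dx=0$ in $B_2$.

So $Dx$ comes from genus 4, and it pairs to zero with the left side of (6.1). Up to a common sign, the contractions of $\epsilon$ with $\langle\psi^2\ell_1\rangle$ and $\langle\psi\ell_1\rangle$ are $\kappa_2$ and $\kappa_1$. Therefore $x$ pairs to zero with $6\kappa_2-\kappa_1^2$. It also pairs to zero with $72\kappa_2-5\kappa_1^2$, which vanishes in genus 5. Thus it is annihilated by both $\kappa_2$ and $\kappa_1^2$. These classes span $PH^4(\vec M_5)$, by (K1) and Lemma 2.2(a). Hence $x=0$. ∎

**Proof of Theorems A and B.** A class $x$ of genus $g$ killed by $\sigma$ gives an element $\bar\sigma x\in A^1$ with $\delta=3k-2(g+s)-2$. So Proposition 7.2 and Lemma 4.2 show that, for even $k$, the statement $\mathsf S(k,g,s)$ holds in each of the cases
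$$g+s\ge\tfrac{3k}2-1;\qquad s=0\ \text{ and }\ g=\tfrac{3k}2-2;\qquad (k,g,s)=(8,9,1).\tag{7.1}$$

Take $k=8$. By (K1), (K2), Lemma 3.1 and Proposition 3.3, $\mathsf T(8,g,n)$ holds in the following cases:

- $g\le2$;
- $g\le8$ and $g+n\le10$;
- $(g,n)=(9,0)$.

Every other pair has $g+n\ge11$, or equals $(10,0)$ or $(9,1)$. For these pairs, (7.1) gives $\mathsf S(8,g,n)$. Lemma 2.2(b), Corollary 5.3 and induction on $n$ now give $\mathsf T(8,g,n)$ for all $g,n$. By Lemma 2.1, $H^8(\overline M_{g,n})$ is tautological.

This also proves Theorem B for $k\le8$. For even $k\ge10$ and $g\ge3k/2-2$, (7.1) gives $\mathsf S(k,g,s)$ for every $s$. Theorem B follows from Lemma 2.2(b), by induction on $k$ and $n$. Its case $k=10$, together with Lemma 2.1, gives the last assertion of Theorem A. ∎

**Remark.** In degree 10, (7.1) reduces the problem to $g+n\le13$. For $g\le5$ these cases are covered by (K1), (K2) and Liu's result on $M_{5,8}$ [Li]. Thus $H^{10}(\overline M_{g,n})$ is tautological except possibly when $6\le g\le12$.
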